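\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Res}{Res}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Prj}{\mathbb{P}}
\newcommand{\Ol}{\mathcal{O}}
\newcommand{\Xc}{\mathcal{X}}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{conj}[teo]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[teo]{Definition}
\newtheorem*{conv}{Conventions}
\theoremstyle{remark}
\newtheorem{esempio}[teo]{Example}
\newtheorem{question}[teo]{Question}

\title{Rational curves in the multiples of a polarization on a K3 surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It has been conjectured that every polarized K3 surface $(X,H)$ over an algebraically closed field contains infinitely many integral rational curves in the linear systems $|nH|$. We disprove this: every supersingular K3 surface in characteristic $2$ has polarizations for which there is no such curve at all. On the other hand, we prove the conjecture in characteristic $0$ for every Picard rank. In Picard rank $20$ we find an integral rational curve in $|nH|$ for all large $n$. We also prove the conjecture for a class of ordinary K3 surfaces over function fields of large characteristic.
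\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a K3 surface and $H$ a polarization on $X$. By a theorem of Bogomolov and Mumford \cite{MM}, some member of $|H|$ is a sum of rational curves. It is much harder to find rational curves of large degree, and harder still to prescribe their classes. The expected statement is the following (cf. \cite{Huy}, Chapter 13).

\begin{conj}\label{conj}
Every polarized K3 surface $(X,H)$ over an algebraically closed field contains infinitely many integral rational curves linearly equivalent to some multiple of $H$.
\end{conj}

Chen \cite{Chen} proved this for very general complex K3 surfaces. Bogomolov, Hassett and Tschinkel \cite{BHT} introduced reduction modulo $p$ into the problem, and with this method Li and Liedtke \cite{LL} found infinitely many rational curves on every complex K3 surface of odd Picard rank. This settles Conjecture \ref{conj} in Picard rank $1$. In higher rank, most of the work concerns the weaker statement in which the classes of the curves are left free. After Bogomolov and Tschinkel \cite{BT} treated elliptic K3 surfaces, Chen, Gounelas and Liedtke \cite{CGL} proved the weaker statement in every characteristic other than $2$ and $3$. They also constructed rational curves in prescribed classes on generic lattice-polarized K3 surfaces \cite{CGL2}, and transferred them to special surfaces when the class is primitive (\cite{CGL}, Theorem C). Conjecture \ref{conj}, however, is about very divisible classes on a given surface.

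Our first result shows that the conjecture is false.

\begin{teo}\label{teo:A}
Let $X$ be a supersingular K3 surface in characteristic $2$. There is a class $L\in\NS(X)$ such that the hyperplane $L^\bot$ meets the ample cone, but does not contain the class of any integral rational curve. In particular, $X$ has infinitely many polarizations $H$ such that no linear system $|nH|$ contains an integral rational curve.
\end{teo}

These surfaces are unirational, so they are covered by rational curves. The obstruction comes from a foliation without singular points. The foliation itself is known: it is the one behind Langer's examples of K3 surfaces with unstable cotangent bundle \cite{Lan}. What we observe is that it has degree zero on some ample classes, and that this excludes rational curves.

Our second result shows that nothing of this kind happens in characteristic $0$.

\begin{teo}\label{teo:B}
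Conjecture \ref{conj} holds in characteristic $0$. More precisely, let $X$ be a K3 surface in characteristic $0$ and $H$ an ample class.
\begin{enumerate}
\item If $\rho(X)\ge2$, there is an $n_0\ge1$ such that $|nH|$ contains an integral rational curve for all large multiples $n$ of $n_0$.
\item If $\rho(X)=20$, then $|nH|$ contains an integral rational curve for all large $n$.
\end{enumerate}
\end{teo}

Let us describe the three steps of the proof. As in \cite{BHT} and \cite{LL}, we specialize $X$ to a surface $Y$ over $\overline{\F}_p$ of larger Picard rank, and we lift rigid stable maps from $Y$ to $X$. Such a $Y$ exists by work of Shankar, Shankar, Tang and Tayou \cite{SSTT}, \cite{Tay}. The difficulty is to keep the lift irreducible. In the first step we take the domain to be a long chain of rational curves, ordered so that no proper initial part has its class in $\NS(X)$. Then every node is smoothed in the lift. This reduces the problem to finding suitable cycles of rational curves on $Y$ whose classes surround $H$.

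In the second step we find these cycles when $Y$ is not supersingular. We approximate isotropic directions by rational curves, and we detect cycles among them from their intersection numbers.

In the third step $Y$ is supersingular, which is unavoidable if $\rho(X)=20$. Rational curves on $Y$ may now move, so all the intersections in the chain have to be transverse. We use nodal fibers of genus $1$ fibrations as cycles. There are enough of them because, for large $p$, the nef cone of $Y$ is spanned by isotropic classes.

The same argument gives a result in positive characteristic.

\begin{teo}\label{teo:C}
There is an absolute constant $p_0$ with the following property. Let $p\ge p_0$, and let $X$ be the geometric generic fiber of a non-isotrivial family of K3 surfaces over a smooth curve over $\overline{\F}_p$. If $X$ is ordinary and $p$ does not divide the discriminant of $\NS(X)$, then Conjecture \ref{conj} holds for every polarization on $X$.
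\end{teo}

Section 1 collects the results that we quote, and Section 2 contains the counterexample. Sections 3, 4 and 5 carry out the three steps above. In Section 6 we deduce Theorems \ref{teo:B} and \ref{teo:C}.

\begin{conv}
K3 surfaces are smooth and projective over an algebraically closed field. A \emph{polarization} is a primitive ample class. From now on a \emph{rational curve} is an integral curve of geometric genus $0$. A K3 surface is \emph{supersingular} if its Picard rank is $22$. We denote a curve and its class by the same letter.
\end{conv}

\section{Setup}

\subsection{Rational curves and specializations}

Every nonzero effective class on a K3 surface is a sum of classes of rational curves; see \cite{MM}, and \cite{BHT}, \cite{LL} for arbitrary characteristic. A uniruled K3 surface has positive characteristic and is supersingular (cf. \cite{CGL}, Section 2.3). No K3 surface has Picard rank $21$ (cf. \cite{Huy}, Chapters 17 and 18).

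\begin{defn}\label{defn:spec}
Let $S$ be a regular integral scheme, of finite type over $\Z$ or over an algebraically closed field. Let $\Xc\to S$ be a smooth projective family of K3 surfaces with geometric generic fiber $X$. Assume that every class in $\NS(X)$ comes from a line bundle on $\Xc$, and that $H\in\NS(X)$ comes from a relatively ample one. A geometric fiber $Y$ over a closed point of $S$ is called a \emph{specialization} of $(X,H)$. We regard $\NS(X)$ as a sublattice of $\NS(Y)$.
\end{defn}

The assumptions on line bundles can always be achieved by shrinking $S$ and passing to a finite cover. The next theorem extends results of \cite{SSTT} and \cite{MST}.

\begin{teo}[\cite{Tay}, Theorems 1.1 and 1.3]\label{teo:jump}
The geometric Picard rank of the fiber of $\Xc\to S$ exceeds $\rho(X)$ at infinitely many closed points in each of the following cases:
\begin{enumerate}
\item $S$ is open in the spectrum of the ring of integers of a number field;
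\item $S$ is a smooth curve over $\overline{\F}_p$ with $p\ge5$, the family is not isotrivial, $X$ is ordinary, and $p$ does not divide the discriminant of $\NS(X)$.
\end{enumerate}
\end{teo}

\subsection{Lattices and limit sets}

If $Y$ is supersingular in characteristic $p>2$, the discriminant group of $\NS(Y)$ is $(\Z/p\Z)^{2\sigma}$, where the \emph{Artin invariant} $\sigma$ takes the values $1,\ldots,10$ \cite{Art}. Up to isometry there is exactly one even lattice $N_{p,\sigma}$ of signature $(1,21)$ with this discriminant group \cite{RS}. If $\sigma\le9$, it has the hyperbolic plane $U$ as a direct summand (\cite{Nik}, Corollary 1.13.5).

A \emph{root} is a class of square $-2$. The hyperplanes orthogonal to the roots are locally finite in the positive cone. They cut it into chambers, which are permuted transitively by the Weyl group, and one of these chambers is the ample cone. If $p\ge5$, every primitive nef isotropic class is the fiber class of a genus $1$ fibration with smooth generic fiber. Its Jacobian is an elliptic K3 surface with the same types of singular fibers (cf. \cite{Huy}, Chapters 2, 8 and 11).

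We will also use two facts about a discrete group of isometries of a hyperbolic space (cf. \cite{Rat}, Chapter 12). If its limit set has more than two points, then the limit set is perfect, every orbit in it is dense, and fixed points of loxodromic elements are dense in it. If the group has finite covolume, then a geodesic ray that does not end at a parabolic fixed point returns to a compact subset of the quotient at arbitrarily large times.

\section{Supersingular K3 surfaces in characteristic $2$}

In this section the characteristic is $2$. Let $\Phi$ be a sextic form on $\Prj^2$ whose partial derivatives cut out a reduced finite scheme. This is the zero scheme of the section $d\Phi$ of $\Omega_{\Prj^2}(6)$, so it consists of $21$ points. The surface $X'$ defined by $w^2=\Phi$ in the total space of $\Ol(3)$ is smooth away from these points. Over each of them it has an ordinary double point: after adding a constant to $w$, its local equation is $w^2=uv$ for suitable formal coordinates $u,v$ on $\Prj^2$. The minimal resolution $X$ of $X'$ is a supersingular K3 surface, and by a theorem of Shimada \cite{Shi} every supersingular K3 surface in characteristic $2$ arises in this way.

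Let $M$ be the pull-back to $X$ of a line, and let $E$ be the sum of the $21$ exceptional curves. Then $M^2=2$, $ME=0$ and $E^2=-42$. We put
$$L=3M-E.$$
The following exact sequence is not new (cf. \cite{Lan}), but we include the short computation.

\begin{lemma}\label{lemma:seq}
There is an exact sequence of vector bundles
$$0\longrightarrow\Ol_X(L)\longrightarrow T_X\longrightarrow\Ol_X(-L)\longrightarrow0.$$
\end{lemma}
\begin{proof}
Over the chart $x_i\ne0$ the fiber coordinate is $w_i=w/x_i^3$. The vector field $\partial/\partial w_i$ is tangent to $X'$, since the characteristic is $2$. It has no zeros on the smooth locus, since it sends $w_i$ to $1$. The assignments $x_i^3\mapsto\partial/\partial w_i$ are compatible, so they embed $\Ol_X(3M)$ as a subbundle of $T_X$ over $X\setminus E$.

The resolution of $w^2=uv$ is covered by two symmetric charts. One of them has coordinates $u$ and $t=w/u$, with $v=ut^2$, and the exceptional curve is $u=0$. In this chart
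$$\frac{\partial}{\partial w}=\frac1u\,\frac{\partial}{\partial t}.$$
So the vector field has a simple pole along $E$, and no zeros remain once the pole is cleared. Hence $\Ol_X(3M-E)$ is a subbundle of $T_X$. The quotient is its inverse because $K_X=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:A}]
Let $C\subset X$ be a rational curve with $LC=0$, and let $f:\Prj^1\to X$ be its normalization. By Lemma \ref{lemma:seq}, the bundle $f^*T_X$ is an extension of $\Ol_{\Prj^1}$ by $\Ol_{\Prj^1}$. Therefore the differential $\Ol_{\Prj^1}(2)\to f^*T_X$ is zero. This is absurd, as $f$ is birational onto $C$.

It remains to find an ample class in $L^\bot$. The partial derivatives of $\Phi$ are quintics that generate the ideal sheaf of the $21$ points. In the charts above this ideal sheaf pulls back to $\Ol_X(-E)$, so $5M-E$ is base point free. The class
$$7M-E=2M+(5M-E)$$
has square $56$, degree $2$ on each exceptional curve, and positive degree on every other curve. Hence it is ample. Finally,
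$$L(7M-E)=21M^2+E^2=0.$$
Thus the ample cone meets the $21$-dimensional rational subspace $L^\bot$ in a non-empty open cone, which contains infinitely many primitive classes.
\end{proof}

\begin{esempio}
Take $\Phi=x_0x_1x_2(x_0^3+x_1^3+x_2^3)$. On each standard chart the partial derivatives are $y+y^4$ and $x+x^4$, so they cut out the reduced set $\Prj^2(\F_4)$. This gives a counterexample to Conjecture \ref{conj} over $\overline{\F}_2$ without using Shimada's theorem.
\end{esempio}

\section{Chains of rational curves}

In this section $Y$ is a specialization of $(X,H)$, defined over the field $k$. Our aim is a criterion on $Y$ that guarantees rational curves in $|nH|$ on $X$.

A stable map is \emph{rigid} if it is an isolated point of the moduli space of stable maps to the given surface. Lifting rigid maps is the basic tool of \cite{BHT} and \cite{LL}. We prove the version that we need, because $n$ may be divisible by the characteristic. The argument is the usual one by semiregularity.

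\begin{lemma}\label{lemma:lift}
Let $f:\Sigma\to Y$ be a rigid stable map of genus $0$ and class $nH$, which maps each component of $\Sigma$ birationally onto a curve. Then $f$ is a specialization of a rigid stable map to $X$ of class $nH$.
\end{lemma}
\begin{proof}
Let $\omega$ be a nonzero $2$-form on $Y$. The map $f^*T_Y\to\omega_\Sigma$, $v\mapsto f^*(\iota_v\omega)$, is generically surjective on every component. So it induces a surjection
$$\tau:H^1(\Sigma,f^*T_Y)\longrightarrow H^1(\Sigma,\omega_\Sigma)=k.$$
We claim that $\tau$ kills all obstructions. Let $A'\to A$ be a small extension of Artin local rings over $S$, with residue field $k$ and kernel $k\epsilon$. Let $\Sigma_{A'}$ be a deformation of $\Sigma$, let $f_A:\Sigma_A\to\Xc_A$ be a deformation of $f$, and let $o\in H^1(f^*T_Y)$ be the obstruction to lifting $f_A$ to $\Sigma_{A'}$.

Choose a set $Q$ consisting of one general point on each component of $f(\Sigma)$. The map $f_A$ has a lift $f'$ over the affine curve $\Sigma\setminus f^{-1}(Q)$, and a lift $f'_x$ near each $x\in f^{-1}(Q)$. Their differences $v_x$ are sections of $f^*T_Y$ with a pole at $x$, and they represent $o$. Thus
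$$\tau(o)=\sum_x\Res_x f^*(\iota_{v_x}\omega).$$
The Fitting ideal of $f_{A*}\Ol_{\Sigma_A}$ defines a relative Cartier divisor $D$ on $\Xc_A$. The map $f'$ lifts $D$ away from $Q$, and the maps $f'_x$ lift it near $Q$. Take formal coordinates $(z,u)$ in which $f'_x$ is $z\mapsto(z,0)$, and write $v_x=a\,\partial_z+b\,\partial_u$ with $a,b\in k((z))$. The corresponding branches of the two lifts of $D$ have equations $u=0$ and $u-\epsilon b=0$. So the obstruction to lifting $\Ol(D)$ is, up to sign, the image in $H^2(Y,\Ol_Y)$ of the sum of the local classes $[b/u]\in H^2_{f(x)}(\Ol_Y)$. Its pairing with $\omega$ is, up to sign,
$$\sum_x\Res_{f(x)}\frac{b\,\omega}{u}=\pm\tau(o).$$
Since $H^1(Y,\Ol_Y)=0$, the bundle $\Ol(D)$ is the restriction of the line bundle on $\Xc$ that defines $nH$. Hence it lifts, and $\tau(o)=0$.

The stack of nodal curves of genus $0$ is smooth of dimension $-3$, and $\chi(f^*T_Y)=2$. By the claim, the space of stable maps to $\Xc/S$ has dimension at least
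$$\dim S-3+h^0(f^*T_Y)-\bigl(h^1(f^*T_Y)-1\bigr)=\dim S$$
at $f$. As $f$ is rigid, this space is quasi-finite over $S$ near $f$. Therefore some component through $f$ dominates $S$, and its generic point is the required map.
\end{proof}

A \emph{branch} of a rational curve $C\subset Y$ is a point of its normalization $\widetilde C$.

\begin{defn}
A \emph{segment} is a triple $(C,a,b)$, where $C\subset Y$ is a rational curve and $a\ne b$ are branches of $C$. The segment $(C',a',b')$ \emph{follows} $(C,a,b)$ if $b$ and $a'$ are different branches over the same point of $Y$; here $C'=C$ is allowed. If $Y$ is supersingular, we only admit curves with unramified normalization, and we require that $b$ and $a'$ have different tangent lines.

This makes the segments the vertices of a directed graph. A \emph{chain} is a walk in this graph, and a \emph{cycle} is a chain whose first segment follows its last one. The class $[Z]$ of a chain $Z$ is the sum of the classes of its curves, counted with multiplicity.
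\end{defn}

A chain defines a stable map of genus $0$, obtained by gluing the normalizations of consecutive curves. We do not glue the two ends, even if the chain is a cycle.

\begin{prop}\label{prop:chain}
Suppose that there is a chain of class $nH$ on $Y$, none of whose proper non-empty initial parts has its class in $\NS(X)$. Then $|nH|$ contains a rational curve on $X$.
\end{prop}
\begin{proof}
We first check that the associated map $f:\Sigma\to Y$ is rigid. If $Y$ is supersingular, then $f$ is unramified, and so it has no first order deformations (\cite{CGL}, Section 2.3).

Otherwise $Y$ is not uniruled, and we argue as in \cite{LL}. Consider a deformation of $f$ over a smooth curve. After a base change, each component of the total space is a family of nodal curves with smooth generic fiber, so it is normal. Its image in $Y$ is a curve $C$, so it maps to $\widetilde C$. As the nodes of $\Sigma$ join different branches, its central fiber is irreducible, and thus isomorphic to $\widetilde C$. Hence the components of $\Sigma$ deform trivially. The nodes cannot move either, since a pair of different branches over one point is isolated in $\widetilde C\times_Y\widetilde C'$.

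By Lemma \ref{lemma:lift}, $f$ is a specialization of a rigid stable map $g$ to $X$. A node of the domain of $g$ would specialize to a node of $\Sigma$, and the initial part of the chain ending there would have its class in $\NS(X)$. So the domain of $g$ is $\Prj^1$. A multiple cover of a rational curve by $\Prj^1$ is not rigid, so $g$ is birational onto its image.
\end{proof}

Let $\ell:\NS(Y)_\R\to\R$ be a linear form that vanishes on $\NS(X)$. We call a chain \emph{positive} (resp. \emph{negative}) if $\ell$ is positive (resp. negative) on each of its curves.

\begin{defn}\label{defn:surround}
Cycles $Z_1,\ldots,Z_m$ \emph{surround} $H$ if the following conditions hold for some such $\ell$:
\begin{enumerate}
\item they lie in one strongly connected component of the graph of segments;
\item $H$ is in the interior of the cone spanned by the $[Z_i]$ in $\NS(Y)_\R$;
\item each $Z_i$ is positive or negative, $Z_1$ is positive and $Z_m$ is negative;
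\item some chain from a segment of $Z_m$ to a segment of $Z_1$ consists of a negative chain followed by a positive chain.
\end{enumerate}
In this case we denote by $G\subseteq\NS(Y)$ the subgroup generated by the classes of all the cycles in that component. It has finite index by (2).
\end{defn}

\begin{teo}\label{teo:crit}
If there are cycles on $Y$ surrounding $H$, then $|nH|$ contains a rational curve on $X$ for all large $n$ such that $nH\in G$.
\end{teo}
\begin{proof}
Complete the chain in (4) to a cycle that shares a segment with every $Z_i$, and rotate it so that it starts where the sign changes in (4). We obtain a cycle $B$ that begins with a positive chain ending in a segment $s_+$ of $Z_1$, and that ends with a negative chain starting in a segment $s_-$ of $Z_m$.

Let $G_0\subseteq G$ be the subgroup of finite index generated by the $[Z_i]$. The classes of the cycles with the same first segment as $B$ form a semigroup that generates $G$, so this semigroup maps onto the finite group $G/G_0$. Fix finitely many such cycles $B'$, so that the classes of the concatenations $BB'B$ represent all the cosets.

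Write $H=\sum\lambda_i[Z_i]$ with all $\lambda_i>0$. Given $nH\in G$, choose $B'$ with $nH-[BB'B]\in G_0$. The element $nH-[BB'B]-\sum\lfloor n\lambda_i\rfloor[Z_i]$ of $G_0$ is bounded independently of $n$. Hence
$$nH=[BB'B]+\sum_ia_i[Z_i]$$
with integers $a_i=n\lambda_i+O(1)$, which are positive for large $n$. We now insert $a_i$ turns around each $Z_i$ into $BB'B$, at a common segment. The positive $Z_i$ go into the first copy of $B$, with $Z_1$ at $s_+$. The negative $Z_i$ go into the last copy, with $Z_m$ at $s_-$. The result is a chain of class $nH$.

Cut this chain into two non-empty parts $P$ and $P'$, so that $\ell([P])=-\ell([P'])$. Suppose first that $P$ ends before the last copy of $B$ begins. Then it contains none of the inserted negative cycles. Either $P$ is positive, or it contains all the turns around $Z_1$, in which case $\ell([P])\ge a_1\ell([Z_1])-O(1)$. Suppose instead that $P'$ lies in the last copy of $B$. Then either $P'$ is negative, or $\ell([P'])\le a_m\ell([Z_m])+O(1)$. In all cases $\ell([P])>0$ for large $n$, so $[P]\notin\NS(X)$, and Proposition \ref{prop:chain} applies.
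\end{proof}

\section{Non-supersingular specializations}

In this section $Y$ is not supersingular, so segments are subject to no tangency conditions.

\begin{lemma}\label{lemma:four}
Let $C_1,\ldots,C_4\subset Y$ be distinct rational curves that meet pairwise. If the three numbers
$$(C_1C_2)(C_3C_4),\qquad(C_1C_3)(C_2C_4),\qquad(C_1C_4)(C_2C_3)$$
are distinct, then there is a cycle all of whose curves are among the $C_i$.
\end{lemma}
\begin{proof}
A curve with two branches over one point gives a cycle of length $1$. Two curves with two common points give a cycle of length $2$, and three curves that meet pairwise in three distinct points give one of length $3$. So, if there is no cycle, the four curves meet only at one common point, and they are unibranch there.

Let $m_i$ be the multiplicity of $C_i$ at this point, and put $d_{ij}=C_iC_j/m_im_j$. P\l oski's inequality for plane branches, which holds in every characteristic \cite{GP}, says that $d_{ij}\ge\min(d_{ik},d_{jk})$ for distinct $i,j,k$. We may assume that $d_{12}$ is the largest of the $d_{ij}$. Then $d_{13}=d_{23}$ and $d_{14}=d_{24}$. Hence $d_{13}d_{24}=d_{14}d_{23}$, against the assumption.
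\end{proof}

\begin{lemma}\label{lemma:join}
Let $Z,Z'$ be cycles with no common curve, whose supports meet. Then there is a chain from a segment of $Z$ to a segment of $Z'$ that consists of curves of $Z$ followed by curves of $Z'$.
\end{lemma}
\begin{proof}
Let $y$ be a common point. There is a segment $(C,a,b)$ of $Z$ such that $C$ has a branch $b^*\ne a$ over $y$. Indeed, take any segment of $Z$ whose curve contains $y$; if its first branch lies over $y$, use the preceding segment and its second branch. In the same way there is a segment $(C',a',b')$ of $Z'$ such that $C'$ has a branch $a^*\ne b'$ over $y$. The required chain consists of the predecessor of $(C,a,b)$ in $Z$, then $(C,a,b^*)$ and $(C',a^*,b')$, and then the successor of $(C',a',b')$ in $Z'$.
\end{proof}

\begin{teo}\label{teo:finite}
Assume $\rho(X)\ge2$. There is a $d_0$, depending only on $\NS(X)$ and $H$, with the following property. Let $Y$ be a specialization with $\rho(X)<\rho(Y)<22$, on which every rational curve $C$ with $HC\le d_0$ has its class in $\NS(X)$. Then there are cycles on $Y$ surrounding $H$.
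\end{teo}
\begin{proof}
Put $h=H/\sqrt{H^2}$. Let $V=h^\bot\subset\NS(Y)_\R$, with the Euclidean product $\langle x,y\rangle=-xy$, and let $V_0=V\cap\NS(X)_\R$. There are finitely many pairs $(V,V_0)$ up to isometry, so we may regard this pair as fixed. Notice that $\dim V\ge2$. Choose a unit vector $e\in V$ orthogonal to $V_0$, and put $\ell(x)=-xe$.

Write the class of a rational curve as $C=(Ch)(h+c)$ with $c\in V$. From $C^2\ge-2$ we get
$$|c|^2\le1+\frac{2H^2}{(HC)^2}.$$
Thus $|c|\le\kappa:=\sqrt{1+2H^2}$ for all $C$. If $C\notin\NS(X)$, then $|c|^2\le1+\varepsilon$, where $\varepsilon=2H^2/d_0^2$. We may assume $\varepsilon<1/2$. Let $\Omega$ be the set of unit vectors $u$ such that $\langle u,e\rangle\ne0$ and the projection of $u$ to $V_0$ has length less than $1/(2\kappa)$. This is an open neighborhood of $\pm e$ in the unit sphere.

We claim that for each $u\in\Omega$ there is a rational curve with $|c-u|^2<3\varepsilon$. Every class in the positive cone is effective, hence a sum of rational curves. So the closed convex hull of the points $c$ contains the unit ball, and some $c$ satisfies $\langle c,u\rangle>1-\varepsilon>1/2$. By the definition of $\Omega$ this $c$ is not in $V_0$. Therefore $|c-u|^2<(1+\varepsilon)+1-2(1-\varepsilon)=3\varepsilon$.

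Choose a basis of $V$ in $\Omega$, and let $u_1,\ldots,u_m$ be its vectors and their opposites, with $\langle u_1,e\rangle>0>\langle u_m,e\rangle$. Take disjoint open balls $U_i$ around the $u_i$ that miss $e^\bot$. We take them so small that $0$ is an interior point of the convex hull of any set meeting every $U_i$. In each $\Omega\cap U_i$ choose four general points $v_1,\ldots,v_4$ on an arc of a circle. The numbers
$$|v_1-v_2||v_3-v_4|,\qquad|v_1-v_3||v_2-v_4|,\qquad|v_1-v_4||v_2-v_3|$$
are then positive and distinct, and $(h+v_a)(h+v_b)=\frac12|v_a-v_b|^2$. None of these choices depends on $d_0$.

If $d_0$ is large, the claim provides $4m$ distinct rational curves that meet pairwise, with four of the points $c$ in each $U_i$, and such that each quadruple satisfies the hypothesis of Lemma \ref{lemma:four}. Let $Z_i$ be a cycle on the $i$-th quadruple. Its class is a positive multiple of an element of $h+U_i$, which gives condition (2) of Definition \ref{defn:surround}. Condition (3) holds because $\ell(C)=(Ch)\langle c,e\rangle$. Conditions (1) and (4) follow from Lemma \ref{lemma:join}.
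\end{proof}

\section{Supersingular specializations}

In this section $Y$ is a supersingular K3 surface in characteristic $p\ge23$, with Artin invariant $\sigma$. We put $N=\NS(Y)$, and we denote by $\Gamma<\Or(N)$ the stabilizer of the nef cone. We say that a primitive nef isotropic class $F$ is \emph{good} if $F^\bot/\Z F$ contains exactly one pair of roots. Equivalently, $|F|$ has a unique reducible fiber, and this fiber has type $\mathrm{I}_2$ or $\mathrm{III}$. The set of good classes is invariant under $\Gamma$.

\begin{lemma}\label{lemma:good}
There is an absolute constant $p_0\ge23$ such that good classes exist if $p\ge p_0$. If moreover $\sigma\le9$, there is a good class $F$ with $FN=\Z$, so that $|F|$ has a section.
\end{lemma}
\begin{proof}
Put $s=\min(\sigma,9)$ and write $N_{p,s}=U\oplus W$. By the uniqueness of $N_{p,\sigma}$, for every $W'$ in the genus of $W$ we have $N\cong U\oplus W'$ if $\sigma\le9$, and $N\cong U(p)\oplus W'$ if $\sigma=10$. An isotropic basis vector of the first summand can be made nef by an isometry. So it suffices to find a $W'$ with exactly one pair of roots.

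For $K\in\{A_1,A_1^2,A_2\}$, let $r(K)$ be the average number of isometric embeddings $K\to W'$ over the genus, with weights $1/|\Or(W')|$. Siegel's formula (cf. \cite{Kit}, Chapter 6) reads
$$r(K)=c_K\,p^{-s\rk K}\prod_q\alpha_q(K,W),$$
where $c_K>0$ depends only on $K$, and the $\alpha_q$ are the local densities. For $q\ne p$ the lattice $W\otimes\Z_q$ is even unimodular of rank $20$. Hence these $\alpha_q$ are positive, take finitely many values for each $q$, and are uniformly $1+O(q^{-2})$. Their product lies between two positive absolute constants.

The lattice $K$ is unimodular at $p$. By Hensel's lemma, $\alpha_p$ is the normalized number of embeddings of $K/pK$ into the nondegenerate quotient of $W/pW$, which has dimension $20-2s\ge2$. This gives $\alpha_p=1\pm p^{s-10}\ge1/2$ for $K=A_1$, and $\alpha_p\le4$ if $\rk K=2$. Therefore
$$r(A_1)>r(A_1^2)+r(A_2)$$
for large $p$. If no $W'$ had exactly one pair of roots, every embedding of $A_1$ would extend to an embedding of $A_1^2$ or of $A_2$, contradicting this inequality.
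\end{proof}

The next lemma is our source of transverse intersections.

\begin{lemma}\label{lemma:trans}
Let $F$ be good. Then $|F|$ has at least four fibers of type $\mathrm{I}_1$. Moreover, every smooth rational curve $R$ with $RF>0$ has at least four points at which it meets such a fiber transversally in a smooth point.
\end{lemma}
\begin{proof}
Write the Jacobian as $y^2=x^3+ax+b$, with $a$ a binary form of degree $8$. A fiber of type $\mathrm{I}_2$ or $\mathrm{III}$ forces $a\ne0$. Additive fibers lie over zeros of $a$, so there are at most $8$ fibers of type $\mathrm{II}$. Since the Euler numbers add up to $24$, at least $24-16-3=5$ fibers have type $\mathrm{I}_1$.

Let $\pi:Y\to\Prj^1$ be the fibration and $d=RF$. All fibers are reduced, so the section $d\pi$ of $\Omega_Y(2F)$ has a finite zero scheme, of length $c_2(\Omega_Y(2F))=24$. Suppose that $\pi|_R$ is inseparable. Then $d\ge p$, and $d\pi$ restricts to a nonzero section of the subbundle $\Ol_R(-R+2F)$ of $\Omega_Y(2F)|_R$. This subbundle has degree $2+2d$. Hence $2+2d\le24$, a contradiction.

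So $\pi|_R$ is separable, and its ramification indices satisfy $\sum(e_x-1)\le2d-2$. The indices with $e_x\ge2$ thus add up to at most $4d-4$. The indices over four fibers of type $\mathrm{I}_1$ add up to $4d$, so at least four of them are equal to $1$.
\end{proof}

We now show that good classes occur in enough directions.

\begin{lemma}\label{lemma:span}
If $0\ne x\in N_\R$ is nef, the roots orthogonal to $x$ do not span $x^\bot$.
\end{lemma}
\begin{proof}
Suppose that they do. Then we may take $x\in N$ primitive. A root lattice of rank at most $21$ has discriminant prime to $p$, while the form on $N/pN$ has rank $22-2\sigma\le20$. This excludes $x^2>0$.

If $x^2=0$, choose $20$ roots in $x^\bot$ that are independent modulo $x$. They generate a root lattice $K$ of rank $20$. Hence $\sigma=1$, and the form on the complement of $K$ in $N\otimes\Z_p$ is divisible by $p$. This complement contains $x$, so $xN\subseteq p\Z$. Then $N+\Z\frac xp$ is an even unimodular lattice of signature $(1,21)$, and there is no such lattice.
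\end{proof}

\begin{prop}\label{prop:hull}
Let $F\ne0$ be a nef isotropic class, and let $\Pi\subset N_\R$ be a finite union of hyperplanes. Then every ample class lies in the interior of the cone spanned by finitely many elements of $\Gamma F\setminus\Pi$.
\end{prop}
\begin{proof}
Let $\Lambda$ be the set of nef isotropic rays in $N_\R$. The nef cone is locally polyhedral inside the positive cone, so by Lemma \ref{lemma:span} all its extremal rays are isotropic. Hence it is spanned by $\Lambda$.

We claim that $\Lambda$ is the limit set of $\Gamma$, acting on the hyperbolic space of $N$. It clearly contains the limit set. Conversely, let $x$ span a ray of $\Lambda$, and suppose first that $x\in N$. By Lemma \ref{lemma:span} there is a $w\in N\cap x^\bot$, not proportional to $x$, that is orthogonal to all the roots in $x^\bot$. The parabolic isometry
$$v\longmapsto v+(vx)w-(vw)x-\tfrac12w^2(vx)x$$
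fixes $x$ and all these roots. A chamber with $x$ in its closure is determined by its signs on these roots, so the isometry lies in $\Gamma$. Thus $x$ is a limit point.

Suppose now that the ray is irrational, so that it is not a parabolic fixed point of $\Or(N)$. The geodesic from an ample point towards $x$ stays in the ample cone. As $\Or(N)$ has finite covolume, there are points $y_j\to x$ on this geodesic and $g_j\in\Or(N)$ such that the $g_j^{-1}y_j$ stay in a compact set. This set meets finitely many chambers, so we may assume that all $g_j^{-1}y_j$ lie in the same chamber. Then $g_jg_1^{-1}\in\Gamma$, and $g_jg_1^{-1}y_1$ is at bounded distance from $y_j$. This proves the claim.

Since $\Lambda$ spans $N_\R$, it has more than two points. So it is perfect, and $\Gamma F$ is dense in it. Moreover, every non-empty open subset $\Lambda'\subseteq\Lambda$ spans $N_\R$. Indeed, take a loxodromic $\gamma\in\Gamma$ with attracting point in $\Lambda'$, and a finite spanning subset of $\Lambda$ that avoids the repelling point; a power of $\gamma$ moves this subset into $\Lambda'$. Therefore $\Lambda\cap\Pi$ is nowhere dense, and $\Gamma F\setminus\Pi$ is dense in $\Lambda$. The convex cone spanned by $\Gamma F\setminus\Pi$ thus has the same interior as the nef cone, and the statement follows.
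\end{proof}

\begin{teo}\label{teo:super}
Let $Y$ be a supersingular specialization of $(X,H)$ in characteristic $p\ge p_0$, and assume $\rho(X)<22$. Then there are cycles on $Y$ surrounding $H$. If $\sigma\le9$, they can be chosen so that $G=\NS(Y)$.
\end{teo}
\begin{proof}
By Lemma \ref{lemma:good} the lattice $N$ contains roots. They span $N_\R$, because $\Or(N)$ acts irreducibly by Borel's density theorem. Every root is an integral combination of smooth rational curves. So we can choose a smooth rational curve $R\notin\NS(X)_\R$, and a form $\ell$ vanishing on $\NS(X)$ with $\ell(R)>0$.

Let $F$ be as in Lemma \ref{lemma:good}, and apply Proposition \ref{prop:hull} with $\Pi=R^\bot\cup\ker\ell$. We obtain good classes $F_1,\ldots,F_m$ with $RF_i>0$ and $\ell(F_i)\ne0$, whose cone contains $H$ in its interior. As $\ell(H)=0$, we may assume $\ell(F_1)>0>\ell(F_m)$.

By Lemma \ref{lemma:trans} there are fibers $D_i\in|F_i|$ of type $\mathrm{I}_1$ that meet $R$ transversally in smooth points $y_i$, with $y_1\ne y_m$. Let $a_i,b_i$ be the two branches at the node of $D_i$. The single segment $(D_i,a_i,b_i)$ is a cycle $Z_i$ of class $F_i$. Whenever $y_i\ne y_j$, we have the chain
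\begin{equation}\label{eq:link}
(D_i,a_i,b_i),\quad(D_i,a_i,y_i),\quad(R,y_i,y_j),\quad(D_j,y_j,b_j),\quad(D_j,a_j,b_j).
\end{equation}
Each $y_i$ differs from $y_1$ or from $y_m$, so the $Z_i$ lie in one strongly connected component. For $(i,j)=(m,1)$, the chain \eqref{eq:link} has two negative segments followed by three positive ones. Hence the $Z_i$ surround $H$.

Assume now $\sigma\le9$, so that $|F_1|$ has a section. Any section $P$ meets the fibers of type $\mathrm{I}_1$ transversally, in distinct smooth points. So we can use $P$ in place of $R$ in \eqref{eq:link} to pass from one of these fibers to another. Starting at $D_1$ and going around two or three fibers, we get cycles with classes $2P$ and $3P$ modulo $\Z F_1$. Thus $G$ contains $F_1$ and all the sections.

Fix a zero section $O$, and let $\Theta$ be the component of the reducible fiber that misses $O$. The lattice $N$ is generated by $F_1$, $\Theta$ and the sections. Some section $P$ meets $\Theta$, since otherwise $\Theta N\subseteq2\Z$ and the discriminant of $N$ would be even. Let $P'$ be twice $P$ in the Mordell--Weil group; it misses $\Theta$. The class $2P-P'-O$ lies in $\Z F_1+\Z\Theta$ and has intersection $2$ with $\Theta$, so it equals $-\Theta$ modulo $\Z F_1$. Therefore $\Theta\in G$, and $G=N$.
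\end{proof}

\section{K3 surfaces in characteristic $0$ and over function fields}

We can now put the last three sections together.

\begin{teo}\label{teo:main}
Let $\Xc\to S$ be as in Definition \ref{defn:spec}, with $\dim S=1$ and $\rho(X)\ge2$. Suppose that the geometric Picard rank of the fiber exceeds $\rho(X)$ at infinitely many closed points of residue characteristic at least $p_0$. Then there is an $n_0\ge1$ such that $|nH|$ contains a rational curve on $X$ for all large multiples $n$ of $n_0$.
\end{teo}
\begin{proof}
Let $d_0$ be as in Theorem \ref{teo:finite}. Integral curves of degree at most $d_0$ in the fibers have bounded arithmetic genus by the Hodge index theorem. So they belong to finitely many components of the relative Hilbert scheme of divisors. Over all but finitely many closed points, they lie on components that dominate $S$, and hence their classes are in $\NS(X)$.

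Choose a specialization $Y$ over one of these points, of characteristic at least $p_0$ and with $\rho(Y)>\rho(X)$. By Theorem \ref{teo:finite} or Theorem \ref{teo:super} there are cycles on $Y$ surrounding $H$. We conclude by Theorem \ref{teo:crit}, with $n_0=[\NS(Y):G]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:B}]
If $\rho(X)=1$, then $X$ contains infinitely many rational curves by \cite{LL}, and their classes are multiples of the polarization. Assume $\rho(X)\ge2$. Spreading out over a smooth variety over $\overline{\Q}$, we obtain a specialization $X_0$ over $\overline{\Q}$ with $\rho(X)\le\rho(X_0)\le20$. A rational curve in $|nH|$ on $X_0$ gives one on $X$, by Proposition \ref{prop:chain} applied to a chain of length $1$. So we may assume that $X$ is defined over a number field. Then (1) follows from Theorems \ref{teo:jump} and \ref{teo:main}.

Let $\rho(X)=20$. By Theorem \ref{teo:jump} there is a specialization $Y$ with $\rho(Y)>20$, in a characteristic $p\ge p_0$ that does not divide the discriminant of $\NS(X)$. Then $Y$ is supersingular. The form on $\NS(Y)/p\NS(Y)$ has rank at least $20$, so $\sigma=1$. By Theorem \ref{teo:super} we can take $G=\NS(Y)$, and (2) follows from Theorem \ref{teo:crit}.
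\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:C}]
If $\rho(X)\ge2$, combine Theorems \ref{teo:jump} and \ref{teo:main}. If $\rho(X)=1$, use \cite{LL}, Theorem 3.4: a non-supersingular K3 surface of odd Picard rank in characteristic at least $5$ contains infinitely many rational curves.
\end{proof}

Our construction needs a specialization of larger Picard rank. It therefore says nothing when $X$ is itself supersingular or defined over $\overline{\F}_p$, and Theorem \ref{teo:A} shows that the conjecture can fail in both situations.

\begin{question}
Are the supersingular K3 surfaces in characteristic $2$ the only ones on which Conjecture \ref{conj} fails for some polarization?
\end{question}

\begin{thebibliography}{CGL22b}

\bibitem[Art74]{Art} M. Artin, \emph{Supersingular K3 surfaces}, Ann. Sci. \'Ecole Norm. Sup. (4) 7 (1974), 543--567.

\bibitem[BHT11]{BHT} F. Bogomolov, B. Hassett and Y. Tschinkel, \emph{Constructing rational curves on K3 surfaces}, Duke Math. J. 157 (2011), 535--550.

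\bibitem[BT00]{BT} F. Bogomolov and Y. Tschinkel, \emph{Density of rational points on elliptic K3 surfaces}, Asian J. Math. 4 (2000), 351--368.

\bibitem[Che99]{Chen} X. Chen, \emph{Rational curves on K3 surfaces}, J. Algebraic Geom. 8 (1999), 245--278.

\bibitem[CGL22a]{CGL} X. Chen, F. Gounelas and C. Liedtke, \emph{Curves on K3 surfaces}, Duke Math. J. 171 (2022); arXiv:1907.01207.

\bibitem[CGL22b]{CGL2} X. Chen, F. Gounelas and C. Liedtke, \emph{Rational curves on lattice-polarised K3 surfaces}, Algebr. Geom. 9 (2022), 443--475.

\bibitem[GP12]{GP} E. R. Garc\'ia Barroso and A. P\l oski, \emph{An approach to plane algebroid branches}, arXiv:1208.0913.

\bibitem[Huy16]{Huy} D. Huybrechts, \emph{Lectures on K3 surfaces}, Cambridge University Press, 2016.

\bibitem[Kit93]{Kit} Y. Kitaoka, \emph{Arithmetic of quadratic forms}, Cambridge University Press, 1993.

\bibitem[Lan15]{Lan} A. Langer, \emph{Generic positivity and foliations in positive characteristic}, Adv. Math. 277 (2015), 1--23.

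\bibitem[LL12]{LL} J. Li and C. Liedtke, \emph{Rational curves on K3 surfaces}, Invent. Math. 188 (2012), 713--727; arXiv:1012.3777.

\bibitem[MST22]{MST} D. Maulik, A. N. Shankar and Y. Tang, \emph{Picard ranks of K3 surfaces over function fields and the Hecke orbit conjecture}, Invent. Math. 228 (2022).

\bibitem[MM83]{MM} S. Mori and S. Mukai, \emph{The uniruledness of the moduli space of curves of genus 11}, in: Algebraic geometry (Tokyo/Kyoto, 1982), Lecture Notes in Math. 1016, Springer, 1983.

\bibitem[Nik80]{Nik} V. V. Nikulin, \emph{Integral symmetric bilinear forms and some of their applications}, Math. USSR Izv. 14 (1980), 103--167.

\bibitem[Rat06]{Rat} J. G. Ratcliffe, \emph{Foundations of hyperbolic manifolds}, 2nd ed., Springer, 2006.

\bibitem[RS83]{RS} A. N. Rudakov and I. R. Shafarevich, \emph{Surfaces of type K3 over fields of finite characteristic}, J. Soviet Math. 22 (1983), 1476--1533.

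\bibitem[SSTT22]{SSTT} A. N. Shankar, A. Shankar, Y. Tang and S. Tayou, \emph{Exceptional jumps of Picard ranks of reductions of K3 surfaces over number fields}, Forum Math. Pi 10 (2022).

\bibitem[Shi04]{Shi} I. Shimada, \emph{Supersingular K3 surfaces in characteristic 2 as double covers of a projective plane}, Asian J. Math. 8 (2004), 531--586.

\bibitem[Tay25]{Tay} S. Tayou, \emph{Picard rank jumps for K3 surfaces with bad reduction}, Algebra Number Theory 19 (2025); arXiv:2203.09559.

\end{thebibliography}

\end{document}
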